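\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\cond}{\operatorname{cond}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\das}{\dashrightarrow}
\newcommand{\inwhich}[1]{\begin{center}{\em In Which}\\[2mm]
  \parbox{3in}{\small #1}\end{center}}

\begin{document}

\begin{center}
{\large\bf ONLY BOUNDEDLY MANY SEMISTABLE CURVES OF GIVEN GENUS
SHARE THEIR PRIMES OF BAD REDUCTION}\\[2mm]
{\it granting Vojta's conjecture}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\addtocounter{section}{-1}
\section{INTRODUCTION}
\inwhich{A Question About Conductors Receives a Bounded Answer.}

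\noindent Throughout, varieties are irreducible and quasi-projective over
$\Qb$, and points are $\Qb$-points.

\subsection{Statement} By Vojta's conjecture we mean his height inequality for
algebraic points of bounded degree, recalled below as Conjecture \ref{vojta}.
Our main result is this:

\begin{thm}[Bounded multiplicity theorem]\label{curves}
Assume Vojta's conjecture. Let $K$ be a number field and let $2g-2+r>0$. There
is a constant $N(K,g,r)$ such that, for every finite set $T$ of primes of $K$,
at most $N(K,g,r)$ isomorphism classes of smooth $r$-pointed curves of genus
$g$ over $K$ have stable reduction everywhere and bad reduction exactly at $T$.
The same holds if, instead of stable reduction, we require the pointed curves
to have no nontrivial automorphisms over $\Qb$.

In particular, the number of elliptic curves over $\Q$ of any given squarefree
conductor is bounded by an absolute constant.
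\end{thm}

The bound depends neither on the primes in $T$ nor on their number.

We deduce this from a statement about an arbitrary variety $U\subset\PP^M$. The
{\em conductor} $\cond(P)$ of a point $P\in U$ is the set of rational primes at
which $P$ is not integral or $\Q(P)$ is ramified. We write $h(P)$ for one plus
the absolute logarithmic height of $P$, and $w(\Sigma)=\sum_{p\in\Sigma}\log p$
for a finite set of primes $\Sigma$. Call $P$ {\bf special} if
\begin{itemize}
\item it lies on a positive dimensional closed subvariety of $U$ which is not
of log general type, or
\item it lies in the image of a morphism $C\times C'\to U$ which factors
through neither projection, where $C$ and $C'$ are smooth curves, not
necessarily projective.
\end{itemize}

\begin{thm}\label{general}
Assume Vojta's conjecture. Given $U$ and numbers $d,\kappa\geq1$, there is a
constant $N$ such that, for every finite set of primes $\Sigma$, at most $N$
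non-special points $P\in U$ satisfy
$$[\Q(P):\Q]\leq d,\qquad \cond(P)\subset\Sigma,\qquad
w(\Sigma)\leq\kappa\,h(P).$$
In particular, the number of non-special points of degree at most $d$ with any
one conductor is bounded in terms of $U$ and $d$.
\end{thm}

Both theorems are conditional, and the constants are ineffective. The geometric
results of sections \ref{variation} and \ref{powers} are unconditional.

\subsection{Main ingredients} Vojta's conjecture bounds the log canonical
height of a sufficiently general point by a multiple of $w(\cond(P))$. Consider
$n$ points of $U$ with the same conductor as one point of $U^n$. Their heights
add up, while the conductor is counted once. For large $n$ such tuples cannot
be Zariski dense, and if $U$ is a curve this finishes the proof. The same
imbalance underlies Langevin's deduction of the Erd\H{o}s--Woods conjecture
from $abc$ \cite{Lv}.

In higher dimension we learn only that the points with a given conductor lie on
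subvarieties $W\subset U$ of bounded degree. These move with the conductor, so
we must work with a family $X\to B$ of subvarieties and with its fibered powers
$X^n_B$, following the correlation method of Caporaso, Harris and Mazur
\cite{CHM}. Fibered power theorems were proved for projective fibers in
\cite{CHM}, \cite{Ha} and \cite{Ab1}, and for pairs by Ascher and Turchet
\cite{AT}.

Two difficulties arise. First, the parameter of $W$ is not an integral point of
$B$, and it brings in primes of its own. It is therefore not enough to know
that $X^n_B$ is of log general type: the positivity has to grow linearly with
$n$. We obtain this from the theory of stable pairs, used much as in \cite{AT},
when the family has maximal variation. Second, without maximal variation one
usually passes to a smaller moduli space, and there the points need no longer
share a conductor. We show instead that such a family sweeps out special
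points.

\subsection{Arithmetic background and applications} The sets counted in Theorem
\ref{curves} are finite by the theorems of Siegel, Mahler, Shafarevich and
Faltings \cite{Fa}. Brumer and Silverman \cite{BS} showed that there are
$O(N^{1/2+\epsilon})$ elliptic curves over $\Q$ of conductor $N$, and that
standard conjectures give $O(N^{c/\log\log N})$. The unconditional exponent was
lowered by Helfgott and Venkatesh \cite{HV}. Over function fields, Caporaso
\cite{Ca} bounded the number of non-isotrivial curves of genus $g\geq 2$ in
terms of $g$, the genus of the base and the {\em number} of bad places.
Vojta's conjecture was applied to a different uniformity question on moduli
spaces by Abramovich and V\'arilly-Alvarado \cite{AVA}.

The case $(g,r)=(0,4)$ is the unit equation. Evertse \cite{Ev} bounded the
number of its solutions exponentially in the number of primes allowed, and the
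number of solutions does tend to infinity for suitable sets of primes
\cite{EST}. Theorem \ref{curves} says that only boundedly many coprime triples
$a+b=c$ have any one radical.

The restrictions in our theorems cannot simply be dropped. Take any number of
semistable elliptic curves over $\Q$ with distinct $j$-invariants, all bad at
$2$. Suitable quadratic twists of them have the same bad primes. Likewise, on
the square of $\PP^1\setminus\{0,1,\infty\}$, all rational points $(x,y)$ with
$y$ fixed and $\cond(x)\subset\cond(y)$ have the same conductor. Products of
this kind occur in the moduli space of abelian varieties, but they avoid its
Hodge generic points:

\begin{cor}\label{abelian}
Assume Vojta's conjecture. Consider the semistable principally polarized
abelian varieties of dimension $g$ over $K$ with Mumford--Tate group
$\mathrm{GSp}_{2g}$. The number of $\Qb$-isomorphism classes of those having
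any one set of primes of bad reduction is bounded in terms of $K$ and $g$.
\end{cor}

Lang conjectured that the number of $S$-integral points on a quasi-minimal
Weierstrass model of an elliptic curve $E/K$ is at most
$c(K)^{1+\#S+\operatorname{rank}E(K)}$. Hindry and Silverman \cite{HS} deduced
this from Szpiro's conjecture. Abramovich \cite{Ab2} showed that the
Lang--Vojta conjecture gives a bound free of the rank, for fixed $S$ and for
the smaller set of {\em stably} integral points. We can remove the rank for all
integral points, and integrality is needed only at the good primes:

\begin{cor}\label{integral}
Assume Vojta's conjecture. There is a constant $c(K)$ such that for every
elliptic curve $E/K$ and every finite set $S$ of primes of $K$, at most
$c(K)\,2^{\#S}$ points of $E(K)$ have nonzero reduction at all primes of good
reduction outside $S$. In particular, the number of integral points on a
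minimal Weierstrass model over $\Q$ is absolutely bounded.
\end{cor}

Proofs of Vojta's conjecture have recently been announced by Alp\"oge and a
collaborator, and by OpenAI; see the accounts in \cite{Tu}, \S1.4 and
\cite{GHX}, \S1. We have not verified these proofs or their precise scope, and
we keep Conjecture \ref{vojta} as a hypothesis.

\section{PRELIMINARIES}
\inwhich{Conductors Are Defined and Compared with Heights, and the Hypothesis
Is Spelled Out.}

\subsection{Definitions} A {\bf good compactification} of a smooth variety $V$
is a smooth projective variety $Z\supset V$ such that $F=Z\setminus V$ is a
simple normal crossings divisor. A {\bf logarithmic $m$-canonical form} on $V$
is a section of $m(K_Z+F)$. We say that $V$ is of {\bf log general type} if
$K_Z+F$ is big. A singular variety is of log general type if a resolution of it
is. These notions do not depend on the choices made.

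Let $V\subset\PP^M$ be a locally closed subvariety and let $P\in V$. The field
$\Q(P)$ is generated by the ratios of the coordinates of $P$, and
$\deg P=[\Q(P):\Q]$. Choose forms $F_1,\ldots,F_s$ whose common zero set is the
boundary $\overline V\setminus V$. We say that $P$ is {\bf integral} at a
finite place $v$ of $\Qb$ if $|F_j(P)|_v\geq\|P\|_v^{\deg F_j}$ for some $j$,
where $\|P\|_v$ is the largest absolute value of a coordinate. The {\bf
conductor} $\cond(P)$ consists of the rational primes which ramify in $\Q(P)$
or lie under a place at which $P$ is not integral.

Fix a model of $V$ over the ring of integers of a number field. Outside a
finite set of primes independent of $P$, the point $P$ is integral at $v$
exactly when it extends to a point of the model with values in the valuation
ring of $v$.

\subsection{Conductors and heights} All varieties in this subsection come with
projective embeddings, and products carry the Segre embedding.

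\begin{lem}\label{functorial}
Let $\phi:V\to V'$ be a morphism. There are a constant $c$ and a finite set of
primes $\Sigma_0$ such that the following hold for $P\in V$.
\begin{enumerate}
\item $h(\phi(P))\leq c\,h(P)$ and
$\cond(\phi(P))\subset\cond(P)\cup\Sigma_0$.
\item If $\phi$ has finite fibers, then $\deg P\leq c\deg\phi(P)$.
\item If $\phi$ is proper, and restricts to an immersion on an open set
$V^\flat$, then $\cond(P)\subset\cond(\phi(P))\cup\Sigma_0$ for
$P\in V^\flat$.
\end{enumerate}
Moreover, for a point $Q=(P_1,\ldots,P_n)$ of a closed subvariety of
$V_1\times\cdots\times V_n$ we have $h(Q)=\sum h(P_i)-(n-1)$ and
$\deg Q\leq\prod\deg P_i$, and $\cond(Q)$ is contained in the union of the
$\cond(P_i)$ and a fixed finite set.
\end{lem}

\noindent{\bf Proof.} On each of finitely many open sets $\phi$ is given by
forms, which bounds $h(\phi(P))$. Choose a number field $k$ over which all the
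data are defined, and extend $\phi$ to a morphism of models over
$\mathcal O_k[1/N]$, proper if $\phi$ is. This morphism takes integral points
to integral points, and $\Q(\phi(P))\subset k\,\Q(P)$, so (1) follows. For (2),
the conjugates of $P$ over $k\,\Q(\phi(P))$ lie in one fiber. In (3), the
valuative criterion shows that $P$ is integral wherever $\phi(P)$ is, and
$\Q(P)\subset k\,\Q(\phi(P))$. The last sentence follows in the same way, since
heights add under the Segre embedding and a product of models is a model of the
product. \qed

\begin{lem}\label{small}
Given $V$ and $d$, there is a constant $c$ such that
$w(\cond(P))\leq c\,h(P)$ for all $P\in V$ of degree at most $d$.
\end{lem}

\noindent{\bf Proof.} The field $\Q(P)$ is generated by a linear combination of
affine coordinates of $P$ with bounded integer coefficients. This generator has
height $O(h(P))$. Every ramified prime divides the discriminant or the leading
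coefficient of its minimal polynomial over $\mathbb Z$, so the ramified primes
contribute $O(h(P))$.

Next choose $j$ with $F_j(P)\neq0$, and let $L$ be the field generated by $P$
and the coefficients of $F_j$. For a place $v$ of $L$ put
$$\lambda_v=\frac{[L_v:\Q_v]}{[L:\Q]}\,
\log\frac{\|P\|_v^{\deg F_j}}{|F_j(P)|_v}.$$
The product formula gives $\sum_v\lambda_v=O(h(P))$, and the sum of the
negative terms is bounded independently of $P$. If $P$ is not integral at a
place $v$ above $p$, then $\lambda_v$ is positive, hence at least
$(\log p)/[L:\Q]$. Since $[L:\Q]$ is bounded, these primes also contribute
$O(h(P))$. \qed

\medskip
By this lemma, the last sentence of Theorem \ref{general} follows from the
rest of it: take $\Sigma$ to be the common conductor.

\subsection{Vojta's conjecture} Let $Z$ be a smooth projective variety with a
simple normal crossings divisor $F$, both defined over a number field $k$, and
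fix a model. For $Q\in Z\setminus F$ and $L=k(Q)$ put
$$N^{(1)}(F,Q)=\frac1{[L:\Q]}\sum_{\mathfrak p}\log\operatorname{Norm}
\mathfrak p,\qquad
d(Q)=\frac{\log|\operatorname{disc}L|}{[L:\Q]},$$
where the sum is over the primes of $L$ at which $Q$ meets $F$.

\begin{conj}[Vojta \cite{Vo}, Conjecture 2.3]\label{vojta}
Let $H$ be an ample divisor on $Z$, let $\epsilon>0$ and let $d\geq1$. There is
a proper closed subset of $Z$ outside which all points $Q$ with
$[k(Q):k]\leq d$ satisfy
$$h_{K_Z+F}(Q)\leq N^{(1)}(F,Q)+d(Q)+\epsilon\,h_H(Q)+O(1).$$
\end{conj}

Vojta shows in \cite{Vo} that this is equivalent to his conjecture for points
of bounded degree without truncation. We use it only through the next lemma.

\begin{lem}\label{use}
Assume Conjecture \ref{vojta}. Let $V\subset\PP^M$ be smooth, with good
compactification $(Z,F)$. Given $\epsilon>0$ and $d$, all points $Q\in V$ of
degree at most $d$ outside a proper closed subset satisfy
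$$h_{K_Z+F}(Q)\leq 2\,w(\cond(Q))+\epsilon\,h(Q)+O(1).$$
\end{lem}

\noindent{\bf Proof.} The primes of $L$ above $p$ contribute at most $\log p$
to $N^{(1)}(F,Q)$, so $N^{(1)}(F,Q)\leq w(\cond(Q))+O(1)$. A prime $p>[L:\Q]$
is at worst tamely ramified in $L$, and contributes at most $\log p$ to $d(Q)$.
It contributes nothing unless it ramifies in $k$ or in $\Q(Q)$. The remaining
primes contribute an amount bounded in terms of $[L:\Q]$. Thus
$d(Q)\leq w(\cond(Q))+O(1)$. Finally $h_H(Q)=O(h(Q))$, by Lemma
\ref{functorial}(1) applied to $V\to Z$. \qed

\section{MODULI OF CURVES AND ABELIAN VARIETIES}
\inwhich{The Moduli Space of Curves Is Found to Have No Special Points, and
Everything Is Reduced to Theorem \ref{general}.}

Let $A_g[3]$ be the moduli space of principally polarized abelian varieties
with symplectic level 3 structure. Let $M_{g,r}[3]$ be the moduli space of
smooth $r$-pointed curves with such a structure on the Jacobian. Both come from
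quasi-projective fine moduli schemes over $\mathbb Z[1/3,\zeta_3]$. We fix
projective embeddings defined over $\Q(\zeta_3)$.

\subsection{Special points} We need three known results.
\begin{enumerate}
\item[(a)] A smooth variety carrying a polarized variation of integral Hodge
structure with generically immersive period map is of log general type (Zuo
\cite{Zu}).
\item[(b)] A variety fibered in curves of log general type over a base of log
general type is of log general type (Kawamata \cite{Ka}).
\item[(c)] Two non-isotrivial families of smooth $r$-pointed curves of genus
$g$ over the same smooth complex curve, having the same monodromy in the
mapping class group, have the same moduli map (the rigidity theorem of Imayoshi
and Shiga \cite{IS}).
\end{enumerate}

\begin{lem}\label{nospecial}
No point of $M_{g,r}[3]$ is special. A point of $A_g[3]$ with Mumford--Tate
group $\mathrm{GSp}_{2g}$ is not special.
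\end{lem}

\noindent{\bf Proof.} By (a), all positive dimensional closed subvarieties of
$A_g[3]$ are of log general type. By (a) and Torelli's theorem the same is true
of $M_{1,1}[3]$ and of $M_{g,0}[3]$ for $g\geq2$, and it is trivially true of
the point $M_{0,3}$. A closed subvariety of $M_{g,r+1}[3]$ is either
generically finite over its image in $M_{g,r}[3]$, or is the full preimage of
that image. By (b) and induction, the property holds for every $M_{g,r}[3]$.

Let $\gamma:C\times C'\to M_{g,r}[3]$ be a morphism which is nonconstant on
some $C\times\{t_0\}$. For $t$ in a small disc around $t_0$, the families over
$C\times\{t\}$ are non-isotrivial and have the same monodromy. By (c),
$\gamma$ is independent of $t$ on this disc, so it factors through $C$. If
there is no such $t_0$, then $\gamma$ factors through $C'$.

Finally let $\gamma:C\times C'\to A_g[3]$ have in its image a point with
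Mumford--Tate group $\mathrm{GSp}_{2g}$. This is then also the generic
Mumford--Tate group on $C\times C'$. The connected algebraic monodromy group
$G$ is normal in the derived group of the generic Mumford--Tate group
(\cite{An}, Theorem 1), so $G$ is trivial or equal to $\mathrm{Sp}_{2g}$. The
connected monodromy groups of the two factors are commuting normal subgroups of
$G$, so one of them is trivial. A period map on an algebraic curve with finite
monodromy is constant. Hence $\gamma$ factors through a projection. \qed

\subsection{Reduction of Theorem \ref{curves} to Theorem \ref{general}}
Let $C$ be one of the pointed curves to be counted, with Jacobian $J$. A choice
of level structure gives a point $P_C\in M_{g,r}[3]$ defined over
$K(\zeta_3,J[3])$. Its degree is bounded in terms of $K$ and $g$, and it
determines $C$ over $\Qb$. Let $T_\Q$ be the set of rational primes under $T$.
We claim that, for a finite set $\Sigma_0$ depending only on $K$, $g$ and $r$,
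\begin{equation}\label{same}
\cond(P_C)\cup\Sigma_0=T_\Q\cup\Sigma_0 .
\end{equation}
We put into $\Sigma_0$ the prime 3, the primes ramified in $K$, and the primes
at which our notion of integrality differs from that given by the moduli
scheme. Let $p\notin\Sigma_0$.

If $p\notin T_\Q$, then $C$ has good reduction above $p$. So $P_C$ is integral
above $p$ and $K(\zeta_3,J[3])$ is unramified there, that is,
$p\notin\cond(P_C)$.

Conversely, suppose that $p\notin\cond(P_C)$. Then $C$ has potentially good
reduction above $p$. If $C$ has stable reduction, it therefore has good
reduction above $p$. Suppose instead that $C$ has no nontrivial automorphisms.
The field $L=K(\zeta_3)\,\Q(P_C)$ is unramified above $p$, and the fiber of the
universal family at $P_C$ is a pointed curve over $L$ with good reduction above
$p$. Its isomorphism with $C$ over $\Qb$ is unique, hence defined over $L$.
Good reduction descends along unramified extensions, so again $p\notin T_\Q$.
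This proves (\ref{same}).

Put $\Sigma=T_\Q\cup\Sigma_0$. By (\ref{same}) and Lemma \ref{small} we have
$\cond(P_C)\subset\Sigma$ and $w(\Sigma)\leq\kappa\,h(P_C)$, with $\kappa$
independent of $T$. Theorem \ref{general} and Lemma \ref{nospecial} now bound
the number of $\Qb$-isomorphism classes.

It remains to count twists. A pointed curve without nontrivial automorphisms
has none. In general the order of the automorphism group is at most some
$\alpha=\alpha(g,r)$. The scheme of isomorphisms between two stable models is
finite and unramified over $\mathcal O_K$. So two twists with stable reduction
become isomorphic over an extension of $K$ of degree at most $\alpha$ which is
unramified at all finite primes. The compositum $K'$ of all such extensions is
finite over $K$ by the Hermite--Minkowski theorem. Counting cocycles on
$\operatorname{Gal}(K'/K)$, we find at most $\alpha^{[K':K]}$ such twists.
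\qed

\subsection{The corollaries} For Corollary \ref{abelian}, attach to each
abelian variety a point of $A_g[3]$. Equation (\ref{same}) holds as before,
because a semistable abelian variety with potentially good reduction has good
reduction. The points are non-special by Lemma \ref{nospecial}, so Theorem
\ref{general} applies.

For Corollary \ref{integral}, let $P\neq O$ be one of the points in question.
The 2-pointed curve $(E,O,P)$ has bad reduction exactly at the bad primes of
$E$ and at a subset of $S$. This leaves at most $2^{\#S}$ possibilities for its
set of bad primes. The curve $E$ has at most 6 automorphisms, and each
nontrivial one fixes at most 4 points. So, apart from at most 20 points $P$
(among them $O$), the pointed curve has no nontrivial automorphisms. Each
isomorphism class arises from at most 6 points. By Theorem \ref{curves} there
are at most $6\,N(K,1,2)\,2^{\#S}+20$ points in all. \qed

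\section{MAXIMAL VARIATION}\label{variation}
\inwhich{A Family of Subvarieties Must Either Vary in Moduli or Sweep Out
Special Points.}

\subsection{Stable pairs} A {\em stable pair} is a projective semi log
canonical pair $(Y,\Gamma)$ with $K_Y+\Gamma$ ample. For the notion of a stable
family we refer to \cite{KP} and \cite{Ko}. We collect the facts that we need.

\begin{thm}[Koll\'ar; Kov\'acs--Patakfalvi]\label{stable}
Let $f:(Y,\Gamma)\to B$ be a stable family over a smooth variety, with klt
general fiber.
\begin{enumerate}
\item There is a moduli morphism $\mu$ from $B$ to a projective variety, such
that $\mu(b)=\mu(b')$ exactly when the fibers over $b$ and $b'$ are isomorphic.
The scheme of isomorphisms between two stable families is finite over their
common base.
\item There are a smooth projective variety $\overline B_1$, a dense open set
$B_1\subset\overline B_1$ and an \'etale map $B_1\to B$, such that the pullback
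of the family to $B_1$ extends to a stable family over $\overline B_1$.
\item If $B$ is projective and $\mu$ is generically finite onto its image, then
$K_{Y/B}+\Gamma$ is big.
\item Let $f_n:Y^n_B\to B$ be the fibered power, with projections $p_i$, and
let $\Gamma_n=\sum p_i^*\Gamma$. Then
$K_{Y^n_B/B}+\Gamma_n=\sum p_i^*(K_{Y/B}+\Gamma)$, and the pair
$(Y^n_B,\Gamma_n+f_n^*\Delta)$ is semi log canonical for every simple normal
crossings divisor $\Delta$ on $B$.
\end{enumerate}
\end{thm}

For (1) and (2) see \cite{KP}, Theorem 1.1 and \S6. For (4) see \cite{Ko},
Chapter 4: fibered products of stable families are stable, and the last
assertion holds for any stable family over a smooth base. As for (3), put
$L=K_{Y/B}+\Gamma$. By \cite{KP}, Theorem 8.1, the sheaf $f_*\mathcal O_Y(qL)$
is big for sufficiently divisible $q$. Hence $q'L-f^*H$ is effective for some
$q'>0$, where $H$ is ample on $B$. Since $L+lf^*H$ is ample for large $l$, the
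divisor $(lq'+1)L$ is big.

\subsection{Log smooth families} A {\bf log smooth family} is a morphism
$X=\overline X\setminus D\to B$ of the following kind: $B$ is smooth,
$\overline X\to B$ is smooth and projective with irreducible positive
dimensional fibers, and $D$ has simple normal crossings over $B$. The volume of
$K_{\overline X_b}+D_b$ is independent of $b$ (\cite{HMX}, Theorem 1.8). So if
one fiber $X_b$ is of log general type, then all are.

In that case fix a rational number $0<a<1$ such that $K_{\overline X}+aD$ is
big over $B$. The pair $(\overline X,aD)$ is klt, so it has a canonical model
$(Y,\Gamma)$ over $B$ by \cite{BCHM}. Recall that the inverse of the birational
map $\overline X\das Y$ contracts no divisor, that $\Gamma$ is the pushforward
of $aD$, and that sufficiently divisible multiples of $K_{\overline X/B}+aD$
and of $K_{Y/B}+\Gamma$ have the same sections. After shrinking $B$, the family
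$(Y,\Gamma)\to B$ is stable with klt fibers. We say that $X\to B$ has {\bf
maximal variation} if the resulting moduli morphism is generically finite onto
its image. The compactification and the number $a$ stay fixed throughout.

\subsection{Families of subvarieties}\label{chow} Let $U\subset\PP^M$ be a
variety. The Chow points of the closures of positive dimensional closed
subvarieties $W\subset U$ of bounded degree form a constructible set. Let $B$
be an irreducible locally closed subset of it, and put
$$\W=\{(P,b):P\in W_b\}\subset U\times B .$$
Distinct points of $B$ give distinct subvarieties $W_b$. After shrinking $B$,
we may assume that $B$ is smooth and that $\W\to B$ is flat with integral
fibers. Then all the fibered powers $\W^n_B$ are irreducible.

Take a log resolution $\overline X$ of the closure of $\W$ in $\PP^M\times B$,
and let $D$ be the preimage of the complement of $\W$. After shrinking $B$
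again, $X=\overline X\setminus D\to B$ is a log smooth family, and $X\to\W$ is
proper and birational on every fiber.

\begin{prp}\label{dichotomy}
Suppose that the points $(P,b)$ with $P$ non-special are Zariski dense in $\W$.
Then the fibers of $X\to B$ are of log general type, and the family has maximal
variation.
\end{prp}

\noindent{\bf Proof.} Some $W_b$ contains a non-special point, and is therefore
of log general type. Hence so is every fiber of $X\to B$, and we may form
$(Y,\Gamma)\to B$ and its moduli morphism $\mu$.

There is a closed subset $R\subset Y$ of codimension at least 2 outside which
$Y\das\overline X$ is an open immersion. Shrinking $B$, we may assume that
$R_b$ has codimension at least 2 in $Y_b$ for every $b$. Outside $R$ the
divisor $D$ corresponds to $\supp\Gamma$. So we get a morphism
$$\psi:Y^\circ=Y\setminus(R\cup\supp\Gamma)\hookrightarrow X\to\W\to U,$$
whose restriction $\psi_b$ maps $Y^\circ_b$ birationally to $W_b$.

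Assume that $\mu$ is not generically finite. We will show that $\psi(y)$ is
special for every $y\in Y^\circ$. Since the image of $Y^\circ$ contains a dense
open subset of $\W$, this contradicts the hypothesis.

Let $y$ lie over $b$. Every component of a fiber of $\mu$ has positive
dimension, so $b$ lies on a curve contracted by $\mu$. Over the normalization
of this curve, the scheme of isomorphisms between our family and the constant
family $(Y_b,\Gamma_b)$ is finite and surjective, by Theorem \ref{stable}(1).
Normalizing a dominating component, we obtain a smooth curve $C'$, a
nonconstant map $\tau:C'\to B$, a point $t_0$ with $\tau(t_0)=b$, and an
isomorphism
$$(Y,\Gamma)\times_BC'\cong(Y_b,\Gamma_b)\times C'.$$
We may assume that this is the identity over $t_0$. We thereby regard each
$\psi_{\tau(t)}$ as a rational map on $Y_b$, and the preimage of $R$ as a
closed subset $R'\subset Y_b\times C'$.

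Choose $t_1\in C'$ with $\tau(t_1)\neq b$. Since $W_{\tau(t_1)}\neq W_b$, there
is a dense open set $O\subset Y_b^\circ$ on which $\psi_b$ is injective,
$\psi_{\tau(t_1)}$ is defined, and the two maps differ at every point.

There is an irreducible projective curve $\overline C\subset Y_b$ which passes
through $y$, meets $O$, and misses $R_b$. Indeed, if $\dim Y_b=1$ then $R_b$ is
empty and we take $Y_b$ itself. Otherwise we take a general complete
intersection of hypersurfaces of high degree through $y$. It is irreducible by
Bertini's theorem on the blowup of $y$, and it misses $R_b$ because
$y\notin R_b$ and $R_b$ has codimension at least 2.

The image of $(\overline C\times C')\cap R'$ in $C'$ is closed and does not
contain $t_0$. Let $C''$ be its complement, and let $C$ be the normalization of
$\overline C\setminus\supp\Gamma_b$. Then $C\times C''$ maps to $Y^\circ$, and
composing with $\psi$ gives a morphism $\gamma:C\times C''\to U$ whose image
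contains $\psi(y)$. As $\overline C$ meets $O$, the morphism $\gamma$ is
nonconstant on $C\times\{t_0\}$. For a general $c\in C$, the map
$t\mapsto\gamma(c,t)$ extends to $t_1$ and takes different values at $t_0$ and
$t_1$. So $\gamma$ factors through neither projection, and $\psi(y)$ is
special. \qed

\section{FIBERED POWERS}\label{powers}
\inwhich{One Pluricanonical Exponent Is Shown to Serve All the Powers at Once.}

\begin{prp}\label{forms}
Let $X\to B$ be a log smooth family of varieties of log general type, with
maximal variation. After a base change by an \'etale map $B_1\to B$, the
following holds. For every embedding $X\subset\PP^l$ there is an integer $m>0$
such that, for every $n$, the Segre embedding of $X^n_B\subset(\PP^l)^n$ is
given, as a rational map, by logarithmic $m$-canonical forms on $X^n_B$.
\end{prp}

\noindent{\bf Proof.} By Theorem \ref{stable}(2), we may assume after base
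change that $B$ is open in a smooth projective variety $\overline B$, and that
the canonical model $(Y,\Gamma)$ extends to a stable family
$(\overline Y,\overline\Gamma)\to\overline B$. Blowing up $\overline B$ and
pulling back the family, we arrange that $\Delta=\overline B\setminus B$ has
simple normal crossings. Adding to $\Delta$ a general member of a sufficiently
ample linear system, and shrinking $B$ accordingly, we also arrange that
$K_{\overline B}+\Delta$ has a nonzero section $\beta$.

By Theorem \ref{stable}(3) the divisor
$L=K_{\overline Y/\overline B}+\overline\Gamma$ is big. So any finite set of
rational functions on $\overline Y$ can be written as ratios of sections of one
multiple of $L$, with a common denominator. As $\overline Y$ is birational to
$X$, we can find a sufficiently divisible $m$ and sections $s_0,\ldots,s_l$ of
$mL$ such that $(s_0:\cdots:s_l)$ is the given embedding of $X$, as a rational
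map. Over $B$ these are sections of $m(K_{\overline X/B}+aD)$. In particular
they are regular sections of $\omega_{X/B}^m$ on $X$.

For $J=(j_1,\ldots,j_n)$ put
$$\eta_J=f_n^*\beta^m\cdot p_1^*s_{j_1}\cdots p_n^*s_{j_n}.$$
Since $X\to B$ is smooth, $\eta_J$ is a regular $m$-canonical form on $X^n_B$.
The ratios of the $\eta_J$ are the ratios of the Segre coordinates. On the
projective birational model $\overline Y^n_{\overline B}$ of $X^n_B$, the same
form is a section of
$$m\Bigl(f_n^*(K_{\overline B}+\Delta)+\sum_ip_i^*L\Bigr)=
m\bigl(K_{\overline Y^n_{\overline B}}+\overline\Gamma_n+f_n^*\Delta\bigr).$$
The pair on the right is semi log canonical by Theorem \ref{stable}(4). Hence
$\eta_J$ has a pole of order at most $m$ along every divisor over
$\overline Y^n_{\overline B}$. This applies to the boundary divisors of a good
compactification of $X^n_B$, so $\eta_J$ is logarithmic. \qed

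\begin{cor}\label{height}
In this situation, let $(Z,F)$ be a good compactification of $X^n_B$. All
points $Q\in X^n_B$ outside a proper closed subset satisfy
$$h(Q)\leq m\,h_{K_Z+F}(Q)+O(1).$$
The closed subset and the bounded term may depend on $n$, but $m$ does not.
\end{cor}

\noindent{\bf Proof.} Outside the base locus of a linear system, the height of
the image of a point is at most its height for the corresponding line bundle,
up to a bounded function. Apply this to the system spanned by the $\eta_J$.
\qed

\section{PROOF OF THE THEOREM}
\inwhich{Many Heights Are Weighed Against a Single Conductor.}

We assume Conjecture \ref{vojta}, and fix $U\subset\PP^M$, $d$ and $\kappa$.
For a finite set of primes $\Sigma$, let $A_\Sigma$ be the set of non-special
points of $U$ satisfying the three conditions of Theorem \ref{general}.

\subsection{Correlation} Let $\W\to B$ be a family of subvarieties of $U$ as in
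\ref{chow}, and fix $d'\geq1$. Let $\mathcal Q_n\subset\W^n_B$ be the set of
points $(P_1,\ldots,P_n,b)$ such that $\deg b\leq d'$ and all the $P_i$ belong
to $A_\Sigma$ for one and the same $\Sigma$. The set $\Sigma$ is allowed to
vary with the point.

\begin{prp}\label{correlation}
For some $n$, the set $\mathcal Q_n$ is not Zariski dense in $\W^n_B$.
\end{prp}

\noindent{\bf Proof.} If the points $(P,b)$ with $P$ non-special are not dense
in $\W$, take $n=1$. Otherwise, by Proposition \ref{dichotomy}, we may apply
Proposition \ref{forms} to the resolution $X\to B$. Under the \'etale base
change made there, points of degree at most $d'$ lift to points of bounded
degree. It is enough to show that the preimage of $\mathcal Q_n$ is not dense.
So we make this base change, increase $d'$, and keep the same notation. Fix
embeddings of $B$ and $X$, and let $m$ be as in Proposition \ref{forms}.

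The morphism $X\to U\times B$ is proper, and maps a dense open set
$X^\flat\subset X$ isomorphically onto an open set $\W^\flat\subset\W$. We may
discard those points of $\mathcal Q_n$ for which some $(P_i,b)$ is outside
$\W^\flat$. Each remaining point lifts to a point
$Q=(x_1,\ldots,x_n)\in X^n_B$. By Lemma \ref{functorial}, the degree of $Q$ is
bounded in terms of $n$ and the fixed data, and
$$\cond(Q)\subset\Sigma\cup\cond(b)\cup\Sigma_n,$$
where the finite set $\Sigma_n$ does not depend on $Q$ or $\Sigma$.

Both $P_i$ and $b$ are images of $x_i$ under fixed morphisms. By the definition
of $A_\Sigma$, Lemma \ref{small} and Lemma \ref{functorial}(1), we have for
{\em each} $i$
$$w(\Sigma)+w(\cond(b))\leq\kappa\,h(P_i)+c_1h(b)\leq c\,h(x_i).$$
The constant $c$ is independent of $n$, since only one factor is involved.
Averaging over $i$ gives
$$w(\cond(Q))\leq\frac cn\,h(Q)+O(1).$$

Now fix $n\geq8mc$ and $\epsilon=1/(4m)$, and let $(Z,F)$ be a good
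compactification of the smooth variety $X^n_B$. By Corollary \ref{height} and
Lemma \ref{use}, all our points $Q$ outside a proper closed subset satisfy
\begin{align*}
h(Q)&\leq m\,h_{K_Z+F}(Q)+O(1)\\
&\leq 2m\,w(\cond(Q))+m\epsilon\,h(Q)+O(1)\\
&\leq\Bigl(\frac{2mc}n+\frac14\Bigr)h(Q)+O(1)\ \leq\ \frac12\,h(Q)+O(1).
\end{align*}
These points have bounded height and bounded degree, so by Northcott's theorem
they are finite in number. As $X^n_B$ has positive dimension, our points are
not dense. \qed

\subsection{Lowering the dimension} What follows is an induction of the kind
used in \cite{CHM} and \cite{AV}. We have to check along the way that the
subvarieties which occur are defined over fields of bounded degree.

\begin{lem}\label{cut}
For every $\delta$ there is an integer $e$ with the following property. Let
$W\subset U$ be a positive dimensional closed subvariety whose closure has
degree at most $\delta$, and let $\Sigma$ be a finite set of primes. Then some
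form of degree at most $e$ vanishes on $A_\Sigma\cap W$ but not on $W$.
\end{lem}

\noindent{\bf Proof.} Put $A=A_\Sigma\cap W$. Taking $e\geq\delta$, we may
assume that every form of degree $\delta$ vanishing on $A$ vanishes on $W$. The
forms of degree $\delta$ vanishing on $W$ are then exactly those vanishing at a
suitable set of at most $\rho=\binom{M+\delta}{M}$ points of $A$. These forms
cut out the closure of $W$. So an automorphism of $\Qb$ fixing those points
fixes the Chow point $b$ of the closure, and $\deg b\leq d'=d^{\rho}$.

The Chow points in question lie in a constructible set depending only on $U$
and $\delta$. By noetherian induction it is enough to take an irreducible
locally closed subset $B$ of this set, and to find an $e$ which works for all
$b$ of degree at most $d'$ in some dense open subset of $B$.

Shrink $B$ as in \ref{chow}. By Proposition \ref{correlation}, there are an
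integer $n$ and a multihomogeneous form $G(z_1,\ldots,z_n;b)$ which vanishes on
$\mathcal Q_n$ but not on $\W^n_B$. After shrinking $B$ again, the form
$G_b=G(\,\cdot\,;b)$ does not vanish identically on $W_b^n$ for any $b$. On the
other hand, for $\deg b\leq d'$ it vanishes on $A^n$, where
$A=A_\Sigma\cap W_b$.

Let $j\geq0$ be the largest integer for which there are points
$P_1,\ldots,P_j\in A$ and $y_{j+1},\ldots,y_n\in W_b$ with
$$G_b(P_1,\ldots,P_j,y_{j+1},\ldots,y_n)\neq0 .$$
Then $j<n$. The form $G_b(P_1,\ldots,P_j,z,y_{j+2},\ldots,y_n)$ in the variable
$z$ is nonzero at $y_{j+1}$, and it vanishes on $A$ by the maximality of $j$.
Its degree is at most the total degree of $G$, which does not depend on $b$ or
$\Sigma$. \qed

\subsection{Conclusion} We claim that for all $q$ and $\delta$ there is a bound
$N(q,\delta)$ for $\#(A_\Sigma\cap W)$, valid for every $\Sigma$ and every
closed subvariety $W\subset U$ of dimension at most $q$ whose closure has
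degree at most $\delta$. For $q=0$ take $N(0,\delta)=1$.

Let $q>0$, and let $e\geq1$ be given by Lemma \ref{cut}. If $W$ has positive
dimension, then by that lemma and B\'ezout's theorem, $A_\Sigma\cap W$ is
contained in at most $e\delta$ closed subvarieties of $U$ of dimension at most
$q-1$ and degree at most $e\delta$. So we may take
$$N(q,\delta)=e\delta\cdot N(q-1,e\delta).$$
The case $W=U$ is Theorem \ref{general}. By section 2, Theorem \ref{curves} and
Corollaries \ref{abelian} and \ref{integral} follow. \qed

\end{document}
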